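# Cyclic vectors in several variables: an invertible noncyclic function on the bidisc and an entropy form of Beurling's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a noncyclic $f\in H^2(\mathbb D^2)$ whose reciprocal lies in $H^q$ for every finite $q$. This settles the invertibility problem for the Hardy spaces of polydiscs and of Dirichlet series, and shows that cyclicity in $H^p(\mathbb D^n)$ depends on $p$. We then give a substitute for outerness: equality in Jensen's inequality for all Jensen measures of finite entropy. This condition is necessary for cyclicity on the polydisc and on the ball, and it characterizes the bounded cyclic functions in $H^p$ of the ball for $0<p<2$. Finally, we characterize the bounded cyclic functions in the Bergman spaces of the polydisc and the ball.

## 1. Introduction

Let $\Omega$ be the polydisc $\mathbb D^n$ or the ball $\mathbb B_n$. Let $X$ be the torus or the sphere, respectively, and let $m$ denote normalized Lebesgue measure on $X$. Write $[f]_p$ for the closure in $H^p(\Omega)$ of the polynomial multiples of $f$. The function $f$ is *cyclic* in $H^p$ if $1\in[f]_p$.

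### Previous results

For $n=1$, the Smirnov–Beurling theorem says that $f$ is cyclic exactly when it is outer, that is, $\log|f(0)|=\int\log|f|\,dm>-\infty$. Rudin [18] found a bounded outer function that is not cyclic in $H^2(\mathbb D^2)$.

Sampat [20] studied cyclicity preserving operators in order to find further necessary conditions, and proved that they are weighted composition operators. Nikolski's recent status report [15, §1.4(D)] records that no useful cyclicity criterion is known in $H^2(\mathbb D^n)$ for $n>1$. The closest known results are these.

* **Special classes.** There are criteria for polynomials [13, 22] and for functions with special Fourier spectra [1, 15].
* **Invertibility.** Nikolski [14] proved that $f$ is cyclic in $H^2$ of a polydisc if $f\in H^{2+\varepsilon}$ and $1/f\in H^\varepsilon$. Dan and Guo [7, §6] extended this. They noted that it is unknown, even in two variables, whether $f,1/f\in H^2$ suffices. For the Bergman space of the disc, the corresponding question was answered negatively by Borichev and Hedenmalm [6].
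* **Bergman spaces.** On the disc, Korenblum [11] and Roberts [17] characterized the bounded cyclic functions: they have no zeros, and their singular measures vanish on Beurling–Carleson sets. See [2] for unbounded functions. In several variables, Amar and Thomas [3] proved cyclicity of zero-free bounded functions in sufficiently large spaces. Massaneda and Thomas [12] showed that no condition of slow decrease suffices in $H^2(\mathbb D^2)$.

### New results

**Theorem A.** *For every $0<p<\infty$ there is a zero-free $f\in H^p(\mathbb D^2)$ such that*

1. *$1/f\in H^q(\mathbb D^2)$ for every $q<\infty$;*
2. *$f$ is not cyclic in $H^p(\mathbb D^2)$;*
3. *$f$ is cyclic in $H^r(\mathbb D^2)$ for every $r<p$.*

The range of $q$ is optimal, since $1/f\in H^\infty$ implies cyclicity. Setting variables equal to zero is a contraction, so the same function works in any number $2\le n\le\infty$ of variables. Thus the three properties of the disc that [21, §2.1] calls norm independence, multiplicativity and invertibility all fail on polydiscs.

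For $p=2$, the Dirichlet series $f(2^{-s},3^{-s})$ and its reciprocal both have square-summable coefficients. Nevertheless, by the correspondence in [10, 14], the dilates $\phi(kx)$, $k\ge1$, of
$$\phi(x)=\sum_{a,b\ge0}\hat f(a,b)\sin(2^a3^b\pi x)$$
are not complete in $L^2(0,1)$.

For the positive results we need three definitions. A probability measure $\nu$ on $X$

* is *representing* if $\int g\,d\nu=g(0)$ for all polynomials $g$;
* is *Jensen* if $\log|g(0)|\le\int\log|g|\,d\nu$ for all polynomials $g$;
* has *finite entropy* if $\nu=\rho m$ with $\int\rho\log\rho\,dm<\infty$.

Every Jensen measure is representing. Consider the condition

> **(J)** $f(0)\ne0$, and $\displaystyle\log|f(0)|=\int_X\log|f|\,d\nu$ for every Jensen measure $\nu$ of finite entropy.

Let **(R)** be the same condition with "representing" in place of "Jensen". For $n=1$ the only representing measure is $m$, so both conditions say that $f$ is outer.

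**Theorem B.** *Let $0<p<\infty$ and $0<q\le\infty$.*

*(a) On $\mathbb D^n$ and on $\mathbb B_n$, every cyclic function in $H^p$ satisfies (J).*

*(b) On $\mathbb D^n$ and on $\mathbb B_n$, if $p<q$ and $f\in H^q$ satisfies (R), then $f$ is cyclic in $H^p$.*

*(c) If $f\in H^q(\mathbb B_n)$ and $\frac1p>\frac12+\frac1q$, then $f$ is cyclic in $H^p(\mathbb B_n)$ if and only if it satisfies (J).*

In particular, (J) characterizes the bounded cyclic functions in $H^1(\mathbb B_n)$. Cyclicity of a bounded function in $H^p(\mathbb B_n)$ is also independent of $p\in(0,2)$. On $\mathbb D^n$, part (b) contains Nikolski's theorem. The function in Theorem A satisfies (R), so (b) is false for $p=q$.

For Bergman spaces the criterion includes $p=2$ and the polydisc. Let $\Omega$ now be the open unit ball of any complex norm $\|\cdot\|$ on $\mathbb C^n$, with normalized volume $V$. For $\alpha>-1$, let $V_\alpha$ be the probability measure proportional to $(1-\|z\|)^\alpha dV$. Let $A^p_\alpha$ be the space of holomorphic functions in $L^p(V_\alpha)$. Put
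$$\ell(z)=\log\frac1{1-\|z\|}.$$
A *disc* is a holomorphic map $b$ from a neighbourhood of $\overline{\mathbb D}$ into $\Omega$. Let $\mathcal D_K$ be the set of discs with $b(0)=0$ and $\int_{\mathbb T}\ell\circ b\,dm\le K$.

**Theorem C.** *Let $0<p\le2$ and $\alpha>-1$. A function $f\in H^\infty(\Omega)$ is cyclic in $A^p_\alpha$ if and only if it is zero-free and, for every $K<\infty$, the family $\{\log|f\circ b|:b\in\mathcal D_K\}$ is uniformly integrable on $\mathbb T$.*

This is a Korenblum–Roberts theorem in every dimension. It shows that, for bounded functions in Bergman spaces, composition tests of the kind suggested by [20] decide cyclicity once they are made uniform. To our knowledge, Theorems B(c) and C are the first criteria for all bounded functions in a classical Hardy or Bergman space of several variables.

**What is not proved.** We do not obtain a necessary and sufficient condition in $H^p(\mathbb D^n)$, or in $H^p(\mathbb B_n)$ for $p\ge2$. In those spaces a gap remains between (J) and (R).

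We use the following standard facts from [18, 19]. Polynomials are dense in $H^p$. A nonzero $f\in H^p$ has nonzero radial limits almost everywhere. The slices $f_\zeta(\lambda)=f(\lambda\zeta)$ satisfy $\|f\|_p^p=\int\|f_\zeta\|_p^p\,dm(\zeta)$, and the radial maximal function of $f$ is in $L^p(m)$.

## 2. The invertible noncyclic function

The idea that nearly maximal growth on a massive set obstructs cyclicity is due to Borichev and Hedenmalm [6]. We produce such growth on the diagonal of the bidisc. To keep the functions pluriharmonic, we shift their spectra by powers of $zw$, in the spirit of [18, §2.4].

In this section $C$ denotes a constant that may depend on $p$, but not on the indices or on the polynomial $g$ considered below.

### 2.1. Construction

Put
$$T_j=2^j,\qquad \theta_j=j^{-1/2},\qquad M_j=\lceil 8^je^{T_j}\rceil,\qquad D_j=4^{j+1}M_j,$$
$$\varepsilon_j=\frac1{T_jD_j},\qquad r_j=1-\varepsilon_j.$$
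Since $M_{j+1}\ge4e^{T_j}M_j$, we have
$$D_j\le M_{j+1},\qquad \varepsilon_{j+1}\le\frac{\varepsilon_j}2,\qquad M_{j+1}\varepsilon_j\ge8^{-j}e^{T_j},\qquad \frac1{\varepsilon_j}\le8\cdot64^je^{T_j}.\tag{1}$$

Let $\alpha_j=2\pi\theta_j/(3+3\theta_j)$. Define $\tau_j(e^{it})$ to be $1$ for $|t|\le\alpha_j$, to be $-\theta_j$ for $2\alpha_j\le|t|\le\pi$, and to be linear in between. This function has mean zero and Lipschitz constant $O(\sqrt j)$.

Let $a_j$ be the Fejér mean of $\tau_j$ of order $4^j$, so that $\|a_j-\tau_j\|_\infty=O(j^{3/2}4^{-j})$. Let $I_j=\{e^{it}:|t|\le\alpha_j\}$. We can fix $j_0\ge16$ such that, for $j\ge j_0$,
$$\int a_j\,dm=0,\qquad -\theta_j\le a_j\le1,\qquad a_j\ge1-\frac1{T_j}\ \text{ on }I_j,\qquad m(I_j)\ge\frac{\theta_j}3.\tag{2}$$

We also use
$$\chi_j(e^{it})=\Big|\frac1{M_j}\sum_{k=0}^{M_j-1}e^{ikt}\Big|^2 .$$
It satisfies $\chi_j(1)=1$ and $\int\chi_j\,dm=1/M_j$, and
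$$0\le\chi_j(e^{it})\le\min\Big\{1,\frac{\pi^2}{M_j^2t^2}\Big\}\qquad(|t|\le\pi).$$

Define real trigonometric polynomials on $\mathbb T^2$ by $h_{j_0-1}=0$ and $h_j=h_{j-1}+\Delta_j$, where
$$\Delta_j(z,w)=a_j\big((zw)^{3M_j}\big)\,\chi_j(z\bar w)\,\big(T_j-h_{j-1}(z,w)\big).$$
Equivalently,
$$T_j-h_j=(T_j-h_{j-1})\Big(1-a_j\big((zw)^{3M_j}\big)\chi_j(z\bar w)\Big).\tag{3}$$

**Size.** The last factor in (3) lies in $[0,1+\theta_j]$. By induction, $h_j\le T_j$. Let $\omega_j$ be the maximum of the negative part of $h_j$. Then (3) gives $\omega_j\le(1+\theta_j)\omega_{j-1}+\theta_jT_j$. Since $\theta_j\le1/4$,
$$\frac{\omega_j}{T_j}\le\frac58\,\frac{\omega_{j-1}}{T_{j-1}}+\theta_j.$$
Consequently
$$|h_j|\le T_j,\qquad \frac{\omega_j}{T_j}\to0,\qquad |\Delta_j(z,w)|\le2T_j\chi_j(z\bar w).\tag{4}$$
In particular $\|\Delta_j\|_1\le2T_j/M_j$, so $h=\sum_j\Delta_j$ converges in $L^1(\mathbb T^2)$.

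**Spectrum.** We claim that the two coordinates of each frequency of $\Delta_j$ have the same sign, and have moduli in $[M_j,D_j]$.

By induction and (1), the frequencies of $h_{j-1}$ have coordinates of modulus at most $M_j$. Hence those of $\chi_j(z\bar w)(T_j-h_{j-1})$ have coordinates of modulus at most $2M_j$. The remaining factor of $\Delta_j$ has frequencies $(3kM_j,3kM_j)$ with $1\le|k|\le4^j$. This proves the claim.

Therefore $\Delta_j=\operatorname{Re}Q_j$ on $\mathbb T^2$, where $Q_j$ is a holomorphic polynomial with at most $D_j^2$ monomials. Each monomial has total degree at least $2M_j$ and a coefficient of modulus at most $2\|\Delta_j\|_1\le1$. For $|z|,|w|\le r_j$ it follows that
$$\sum_{k>j}|Q_k(z,w)|\le\sum_{k>j}D_k^2\exp(-2M_k\varepsilon_{k-1})\le C,\tag{5}$$
by (1) and $\log D_k=O(2^k)$.

Thus $F=\sum_jQ_j$ is holomorphic on $\mathbb D^2$, $F(0)=0$, and $\operatorname{Re}F$ is the Poisson integral of $h$. We take
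$$f=e^{F/p}.$$

### 2.2. Integrability

Let $\delta_j=2^j/M_j\le4^{-j}e^{-T_j}$. Consider the decreasing sets
$$U_j=\{(z,w)\in\mathbb T^2:|\arg(z\bar w)|\le\delta_j\},$$
which satisfy $m(U_j)\le\delta_j$. By (4), $|\Delta_k|\le2\pi^22^{-k}$ outside $U_k$. Hence $|h-h_j|\le1$ outside $U_{j+1}$, for every $j\ge j_0-1$.

Up to a null set, the torus is the union of the complement of $U_{j_0}$ and the sets $U_j\setminus U_{j+1}$. Therefore
$$\int e^h\,dm\le e\Big(1+\sum_j\delta_je^{T_j}\Big)<\infty .$$
Since $\omega_j/T_j\to0$, we also have, for every $s>0$,
$$\int e^{-sh}\,dm\le e^s\Big(1+\sum_j\delta_je^{s\omega_j}\Big)<\infty .$$

By convexity of the exponential, $|f|^p$ and $|f|^{-sp}$ are bounded by the Poisson integrals of $e^h$ and $e^{-sh}$. So $f\in H^p$, and $1/f\in H^q$ for all finite $q$.

### 2.3. Noncyclicity

**Step 1: $f$ is large on the diagonal.** Put
$$u(\lambda)=\operatorname{Re}F(\lambda,\lambda),\qquad u_j(\lambda)=\sum_{k\le j}\operatorname{Re}Q_k(\lambda,\lambda),\qquad E_j=\{\lambda\in\mathbb T:\lambda^{6M_j}\in I_j\}.$$
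Then $m(E_j)\ge\theta_j/3$. By (2), (3), (4) and $\chi_j(1)=1$, we have $u_j\ge T_j-2$ on $E_j$.

The harmonic polynomial $u_j$ has degree at most $2D_j$ and is bounded by $T_j$ on $\overline{\mathbb D}$. Bernstein's inequality for conjugate trigonometric polynomials [23] and the maximum principle give $|r\,\partial_ru_j|\le CD_jT_j$ on $\overline{\mathbb D}$. Hence $|u_j(r_j\lambda)-u_j(\lambda)|\le C$ for $\lambda\in\mathbb T$. Together with (5), this gives
$$u(r_j\lambda)\ge T_j-C\qquad(\lambda\in E_j).\tag{6}$$

**Step 2: a bound for $g$ on the sets $r_jE_j$.** Let $P_r$ be the Poisson kernel of the disc. For $H\in H^p(\mathbb D^2)$,
$$|H(r\lambda,r\lambda)|^p\le\int_{\mathbb T^2}P_r(\lambda\bar z)P_r(\lambda\bar w)|H(z,w)|^p\,dm(z,w).$$
Integrating in $\lambda$ and using $P_r\le2/(1-r)$ for one factor, we get
$$\int_{\mathbb T}|H(r\lambda,r\lambda)|^p\,dm(\lambda)\le\frac2{1-r}\|H\|_p^p.\tag{7}$$

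Let $g$ be any polynomial with $\|gf\|_p\le2$, and put $G(\lambda)=g(\lambda,\lambda)$. By (7), (6) and (1),
$$\int_{E_j}|G(r_j\lambda)|^p\,dm(\lambda)\le\frac{Ce^{-T_j}}{\varepsilon_j}\le C\,64^j.$$
The function $W=\log^+|G|^p$ is subharmonic and bounded on $\mathbb D$. Write $W_j(\lambda)=W(r_j\lambda)$. Since $W\le j\log64+2(64^{-j}|G|^p)^{1/2}$, we obtain
$$\|1_{E_j}W_j\|_{L^2(\mathbb T)}\le Cj.\tag{8}$$

**Step 3: the bound spreads to whole circles.** Let $s=r_{j-1}/r_j$. By (1), $1-s\ge\varepsilon_{j-1}/2$, and therefore $s^{6M_j}\to0$ as $j\to\infty$. The Fourier coefficients of $1_{E_j}$ are supported on $6M_j\mathbb Z$ and have modulus at most $m(E_j)$. Hence, for all large $j$,
$$P_s*1_{E_j}\ge m(E_j)\Big(1-2\sum_{k\ge1}s^{6kM_j}\Big)\ge\frac{\theta_j}6\qquad\text{on }\mathbb T.$$

By subharmonicity, and the Cauchy–Schwarz inequality on the complement of $E_j$,
$$W_{j-1}\le P_s*W_j\le P_s*(1_{E_j}W_j)+\Big(1-\frac{\theta_j}6\Big)^{1/2}\big(P_s*W_j^2\big)^{1/2}.$$
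Taking $L^2$ norms and using (8) gives
$$\|W_{j-1}\|_2\le Cj+\Big(1-\frac{\theta_j}{12}\Big)\|W_j\|_2 .$$

Now iterate this inequality. The remainder tends to zero, because $W$ is bounded and $\sum\theta_j=\infty$. Moreover $\sum_{k<i<j}\theta_i\ge2(\sqrt j-\sqrt{k+1})$. Thus, for all large $k$,
$$\|W_k\|_2\le C\sum_{j>k}j\,e^{-(\sqrt j-\sqrt{k+1})/6}\le Ce^{\sqrt k}.\tag{9}$$
Neither the constant nor the range of $k$ depends on $g$.

**Step 4: contradiction.** Suppose that $g_if\to1$ in $H^p$ for some polynomials $g_i$. Then $\|g_if\|_p\le2$ for large $i$, and $|g_i(\lambda,\lambda)|^p\to e^{-u(\lambda)}$ locally uniformly. So (9) gives
$$\int_{\mathbb T}u^-(r_k\lambda)\,dm\le Ce^{\sqrt k}$$
for all large $k$. But $u$ is harmonic and $u(0)=0$, so (6) gives
$$\int_{\mathbb T}u^-(r_k\lambda)\,dm=\int_{\mathbb T}u^+(r_k\lambda)\,dm\ge\frac{2^k-C}{3\sqrt k}.$$
These bounds are incompatible. This proves assertions 1 and 2 of Theorem A. Assertion 3 is proved at the end of Section 4.

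## 3. From plurisubharmonic to holomorphic functions

We use the following result.

**Berndtsson's theorem** [4, Theorem 1.1]. *Let $D\subset\mathbb C_t\times\mathbb C^n_z$ be a pseudoconvex domain, and let $\phi$ be plurisubharmonic on $D$. Let $K_t$ be the Bergman kernel of the slice $D_t$ with weight $e^{-\phi(t,\cdot)}$. Then $\log K_t(z,z)$ is plurisubharmonic or identically $-\infty$ on $D$.*

The next lemma is a form of the sharp Ohsawa–Takegoshi theorem; compare Guan and Zhou [9]. We give a short proof by the method of Berndtsson and Lempert [5].

**Lemma 1.** *Let $\Omega$ be the open unit ball of a complex norm on $\mathbb C^n$. Let $\varphi$ be plurisubharmonic near $\overline\Omega$, with $\varphi(0)>-\infty$. There is a holomorphic $g$ on $\Omega$ with $g(0)=1$ such that*
$$\int_\Omega|g|^2e^{-\varphi}c(\|z\|)\,dV\le e^{-\varphi(0)}\int_\Omega c(\|z\|)\,dV\tag{10}$$
*for every nondecreasing $c:[0,1)\to[0,\infty)$. If $\Omega=\mathbb B_n$ and $\varphi$ is real-valued and continuous, then $g\in H^2$ and*
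$$\int_X|g|^2e^{-\varphi}\,dm\le e^{-\varphi(0)}.\tag{11}$$

*Proof.* Choose $R>1$ such that $\varphi$ is plurisubharmonic on $R\Omega$. For $|t|<R$ put
$$\mu(t)=\inf\Big\{\int_\Omega|g(z)|^2e^{-\varphi(tz)}\,dV:\ g\text{ holomorphic on }\Omega,\ g(0)=1\Big\}.$$
Then $1/\mu(t)$ is the corresponding weighted Bergman kernel at $(0,0)$, and $\mu(0)=e^{-\varphi(0)}$.

Berndtsson's theorem, applied on $\{|t|<R\}\times\Omega$, shows that $-\log\mu$ is subharmonic. This function is radial, so it is nondecreasing in $|t|$. Hence $\mu(1)\le\mu(r)\le e^{-\varphi(0)}$ for $0\le r\le1$.

By normal families, the infimum $\mu(1)$ is attained by some $g$. A change of variables gives
$$\int_{r\Omega}|g|^2e^{-\varphi}\,dV=r^{2n}\int_\Omega|g(rz)|^2e^{-\varphi(rz)}\,dV\ge r^{2n}\mu(r)\ge r^{2n}\mu(1).$$
Subtracting this from the integral over $\Omega$, we get
$$\int_{\Omega\setminus r\Omega}|g|^2e^{-\varphi}\,dV\le(1-r^{2n})\mu(1)\le e^{-\varphi(0)}\,V(\Omega\setminus r\Omega).\tag{12}$$
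Integrating (12) over the level sets of $c$ gives (10).

On the ball, (12) and polar coordinates give
$$\liminf_{r\to1}\int_X|g(r\zeta)|^2e^{-\varphi(r\zeta)}\,dm(\zeta)\le e^{-\varphi(0)}.$$
Since $\varphi$ is bounded and the integral means of $g$ increase, $g\in H^2$. Fatou's lemma now gives (11). ∎

## 4. Proof of Theorem B

We shall use Young's inequality in the form
$$xy\le x\log x+e^y\qquad(x\ge0,\ y\in\mathbb R).\tag{13}$$
It shows that $\log^+|H|\in L^1(\nu)$ whenever $\nu$ has finite entropy and $H\in L^s(m)$ for some $s>0$.

### 4.1. Necessity

Let $\nu$ have finite entropy. If $H_j\to H$ in $L^p(m)$, then
$$\limsup_j\int\log|H_j|\,d\nu\le\int\log|H|\,d\nu.\tag{14}$$
To see this, pass to a subsequence that realizes the upper limit and satisfies $\sum\|H_j-H\|_p^p<\infty$. Then $H_j\to H$ almost everywhere and $\sup_j|H_j|\in L^p(m)$. By (13), the functions $\log|H_j|$ have a common $\nu$-integrable majorant, so Fatou's lemma applies.

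Now let $\nu$ also be Jensen, and let $g_jf\to1$ in $H^p$ with polynomials $g_j$. Then $f(0)\ne0$ and $g_j(0)\to1/f(0)$. Applying (14) to polynomials converging to $f$ gives
$$\log|f(0)|\le\int\log|f|\,d\nu<\infty.$$
Applying (14) to $g_jf$ gives
$$0\ge\limsup_j\Big(\log|g_j(0)|+\int\log|f|\,d\nu\Big)=-\log|f(0)|+\int\log|f|\,d\nu.$$
This proves (a).

### 4.2. Two lemmas

The first lemma combines the separation argument behind Edwards' duality theorem (see [8]) with the Gibbs variational principle.

**Lemma 2.** *Let $\mathcal C\subset C(X,\mathbb R)$ be a convex cone containing $0$. Let $w>0$ almost everywhere, with $w\in L^t(m)$ for some $1<t<\infty$. Suppose that $\int\log w\,d\nu\le0$ for every probability measure $\nu$ of finite entropy that is nonnegative on $\mathcal C$. Then*
$$\inf_{v\in\mathcal C}\int e^vw\,dm\le1.$$

*Proof.* The functional $\Phi(\phi)=\log\int e^\phi w\,dm$ is convex and continuous on $C(X,\mathbb R)$. Suppose that $a=\inf_{\mathcal C}\Phi>0$. The open convex set $U=\{\Phi<a\}$ is nonempty and disjoint from the cone $\mathcal C$. By the Hahn–Banach theorem there is a real measure $\nu$ with
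$$\int\phi\,d\nu<0\le\int v\,d\nu\qquad(\phi\in U,\ v\in\mathcal C).$$
The set $U$ is stable under subtraction of nonnegative functions, so $\nu\ge0$. Normalize $\nu$ to have mass one.

For every $\phi$ and every $\delta>0$, the function $\phi-\Phi(\phi)+a-\delta$ belongs to $U$. Therefore
$$\int\phi\,d\nu\le\Phi(\phi)-a.\tag{15}$$
By bounded approximation almost everywhere with respect to $m+\nu$, this extends to bounded Borel functions $\phi$. Take $\phi=N1_E$ with $m(E)=0$ and let $N\to\infty$. This shows that $\nu=\rho m$ for some density $\rho$.

Next let $\phi_N$ be $\log(\rho/w)$ truncated to $[-N,N]$. Then $e^{\phi_N}w\le\rho+e^{-N}w$. The negative part of $\rho\log(\rho/w)$ is at most $w$. So (15) and monotone convergence show that $\rho\log(\rho/w)$ is integrable, with
$$\int\rho\log\frac\rho w\,dm\le-a.$$

By (13), $t\rho\log w\le\rho\log\rho+w^t$. Hence, pointwise,
$$\Big(1-\frac1t\Big)\rho\log\rho\le\rho\log\frac\rho w+\frac{w^t}t.$$
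Thus $\nu$ has finite entropy. Since entropy is nonnegative,
$$\int\log w\,d\nu=\int\rho\log\rho\,dm-\int\rho\log\frac\rho w\,dm\ge a>0.$$
This contradicts the hypothesis. ∎

**Lemma 3.** *If $H_j\in H^p(\Omega)$, $H_j(0)=1$ and $\|H_j\|_p\to1$, then a subsequence of $(H_j)$ converges to $1$ in $H^p$.*

*Proof.* Suppose first that $n=1$, and fix an integer $k\ge2/p$. Write $H_j=B_jO_j^k$, where $B_j$ is a Blaschke product times a unimodular constant and $O_j(0)>0$. Then
$$1\le O_j(0)\le\|O_j\|_2\le\|H_j\|_p^{1/k}\to1,\qquad B_j(0)=O_j(0)^{-k}\to1.$$
So $O_j\to1$ and $B_j\to1$ in $H^2$. Hence $H_j\to1$ in measure.

For general $n$, every slice of $H_j$ has norm at least $1$, and the mean of the $p$th powers of these norms tends to $1$. Along a subsequence, the slice norms therefore tend to $1$ for almost every $\zeta$. The case $n=1$ and Fubini's theorem give $H_j\to1$ in measure on $X$. Convergence in measure together with convergence of the norms implies convergence in $L^p$. ∎

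### 4.3. Sufficiency

We may assume $f(0)=1$. By Lemma 3, it suffices to find functions $H\in[f]_p$ with $H(0)=1$ and $\|H\|_p$ arbitrarily close to $1$.

**Proof of (b).** Apply Lemma 2 with $w=|f|^p$ and
$$\mathcal C=\{\operatorname{Re}g:\ g\text{ a polynomial},\ g(0)=0\}.$$
A probability measure that is nonnegative on this linear space is representing, so (R) supplies the hypothesis. Given $\eta>0$, we obtain such a polynomial $g$ with $\int e^{\operatorname{Re}g}|f|^p\,dm\le1+\eta$. Take $H=e^{g/p}f$.

**Proof of (c).** Necessity is part (a). Assume (J), and define $s$ by $1/s=1/p-1/2$. Then $0<s<q$.

Let $\mathcal C$ consist of the restrictions to $X$ of the continuous real-valued plurisubharmonic functions $v$ on $\mathbb C^n$ with $v(0)=0$. For every polynomial $g$ and every $\delta>0$, this cone contains
$$\log(|g|^2+\delta)-\log(|g(0)|^2+\delta).$$
Letting $\delta\to0$ shows that a probability measure that is nonnegative on $\mathcal C$ is Jensen.

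Given $\eta>0$, Lemma 2 with $w=|f|^s$ therefore gives $v\in\mathcal C$ such that
$$\int e^v|f|^s\,dm\le1+\eta.$$
Lemma 1 with $\varphi=2v/s$ gives $g\in H^2(\mathbb B_n)$ such that $g(0)=1$ and $\|ge^{-v/s}\|_2\le1$. By Hölder's inequality,
$$\|gf\|_p\le\|ge^{-v/s}\|_2\,\|e^{v/s}f\|_s\le(1+\eta)^{1/s}.$$
If polynomials $g_j$ converge to $g$ in $H^2$, then $\|(g_j-g)f\|_p\le\|g_j-g\|_2\|f\|_s\to0$. So $H=gf$ belongs to $[f]_p$. This proves Theorem B. ∎

### 4.4. End of the proof of Theorem A

Suppose that $f,1/f\in H^s$ for some $s>0$. We show that $f$ satisfies (R).

Let $\nu$ be a representing measure of finite entropy. For $r<1$, the function $\log f(r\,\cdot)$ is a uniform limit of polynomials on $\overline\Omega$. Hence
$$\int\log|f(r\zeta)|\,d\nu(\zeta)=\log|f(0)|.$$
The radial maximal functions of $f$ and $1/f$ lie in $L^s(m)$. By (13), $\sup_r\big|\log|f(r\zeta)|\big|$ is $\nu$-integrable. Dominated convergence now gives (R).

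This applies to the function constructed in Section 2. By Theorem B(b), that function is cyclic in $H^r$ for every $r<p$. The proof of Theorem A is complete. ∎

## 5. Proof of Theorem C

Assume $|f|\le1$. A cyclic function is zero-free, so in both directions we may work with the nonnegative pluriharmonic function $u=-\log|f|$. The uniform integrability condition reads
$$\lim_{M\to\infty}\ \sup_{b\in\mathcal D_K}\int_{\mathbb T}(u\circ b-M)^+\,dm=0\qquad\text{for every }K<\infty.\tag{16}$$

### 5.1. Necessity

Apply the submean inequality to $|H|^p$ on $z+\frac12(1-\|z\|)\Omega$. This gives
$$|H(z)|\le C\|H\|_{A^p_\alpha}\,e^{\gamma\ell(z)},\qquad \gamma=\frac{2n+\alpha}p.$$

Let $f$ be cyclic. Since $f$ is bounded, each $f^{k-1}$ is a limit of polynomial multiples of $f^k$. Hence every power $f^k$ is cyclic. So, for each $k\ge1$, there is a polynomial $g$ with
$$|gf^k-1|\le\tfrac12e^{\gamma\ell}\quad\text{on }\Omega.$$

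Choose $M$ with $|g|\le e^{kM}$ on $\Omega$. Then $\log|gf^k|$ is at most $\log2+\gamma\ell$, and it is also at most $k(M-u)$. Therefore
$$\log|gf^k|\le\log2+\gamma\ell-k(u-M)^+.$$
We also have $|g(0)f(0)^k|\ge1/2$. For $b\in\mathcal D_K$, the submean inequality for $\log|gf^k|\circ b$ now yields
$$\int_{\mathbb T}(u\circ b-M)^+\,dm\le\frac{\log4+\gamma K}k.$$
As $k$ is arbitrary, (16) follows.

### 5.2. Sufficiency

We use the following result.

**Poletsky's theorem** [16]. *If $\beta$ is upper semicontinuous on a domain $\Omega\subset\mathbb C^n$, then*
$$\psi(z)=\inf\Big\{\int_{\mathbb T}\beta\circ b\,dm:\ b\text{ a disc in }\Omega,\ b(0)=z\Big\}$$
*is plurisubharmonic or identically $-\infty$.*

Constant discs show that $\psi\le\beta$.

Assume (16). By the continuous inclusions between the spaces, it suffices to treat $p=2$ and $-1<\alpha\le0$.

Fix $0<\varepsilon<(1+\alpha)/2$ and put $K=u(0)/\varepsilon$. Choose $M\ge0$ so that the supremum in (16) is at most $\varepsilon$, and set
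$$\beta=\varepsilon\ell-(u-M)^+.$$
Let $b$ be a disc with $b(0)=0$. If $b\in\mathcal D_K$, then $\int\beta\circ b\,dm\ge-\varepsilon$. If $b\notin\mathcal D_K$, then, because $u\circ b$ is harmonic,
$$\int\beta\circ b\,dm\ge\varepsilon K-\int u\circ b\,dm=\varepsilon K-u(0)=0.$$
So Poletsky's theorem gives a plurisubharmonic function $\psi\le\beta$ with $\psi(0)\ge-\varepsilon$.

For $0<r<1$, apply Lemma 1 with $\varphi(z)=2\psi(rz)$ and $c(t)=(1-t)^{\alpha-2\varepsilon}$. Since
$$\psi(rz)\le\varepsilon\ell(z)-(u(rz)-M)^+,$$
we obtain holomorphic functions $H_r$ with $H_r(0)=1$ and
$$\int_\Omega|H_r(z)|^2e^{2(u(rz)-M)^+}\,dV_\alpha\le B_\varepsilon,\qquad B_\varepsilon=e^{2\varepsilon}\int_\Omega e^{2\varepsilon\ell}\,dV_\alpha<\infty .$$

The $H_r$ form a normal family. Let $H$ be a locally uniform limit along a sequence $r\to1$. Then $H(0)=1$, and Fatou's lemma gives
$$\int_\Omega|H|^2e^{2(u-M)^+}\,dV_\alpha\le B_\varepsilon.$$
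In particular $H/f\in A^2_\alpha$.

Polynomials are dense in $A^2_\alpha$, because homogeneous expansions are orthogonal. Since $f$ is bounded, $H=(H/f)f$ lies in the closure of the polynomial multiples of $f$. Finally,
$$\|H-1\|_{A^2_\alpha}^2=\|H\|_{A^2_\alpha}^2-1\le B_\varepsilon-1,$$
and $B_\varepsilon\to1$ as $\varepsilon\to0$. Hence $f$ is cyclic. ∎
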